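\documentclass[reqno,12pt]{amsart}

\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem*{coro}{Corollary}
\newtheorem{propo}{Proposition}
\newtheorem{lemme}{Lemma}

\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\Qb}{\overline{\mathbb{Q}}}

\title{Finiteness properties of Ap\'ery-like recurrences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ and $B$ be integers with $B(A^2-4B)\neq0$. We show that only finitely many $\lambda$ make the solution of $(n+1)^2u_{n+1}=(An^2+An+\lambda)u_n-Bn^2u_{n-1}$ integral, and we bound their number explicitly. We prove similar results for the recurrences modelled on Ap\'ery's recurrence for $\zeta(3)$, and for the accessory parameter of Heun's equation. Neither a geometric origin nor any congruence is assumed. These results come from a holonomy theorem in which a singular point whose local monodromy satisfies a relation of degree $m$ counts as an orbifold point of order $m$, even when this monodromy has infinite order.
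\end{abstract}

\maketitle

\section{Introduction}

\subsection{Classical recurrences of Ap\'ery}

Consider the recurrences
\begin{equation}\label{rec2}
(n+1)^2u_{n+1}=(An^2+An+\lambda)u_n-Bn^2u_{n-1}
\end{equation}
and
\begin{equation}\label{rec3}
(n+1)^3u_{n+1}=(2n+1)(an^2+an+b)u_n-n(cn^2+d)u_{n-1},
\end{equation}
always with $u_{-1}=0$ and $u_0=1$. Each step involves a division, so one expects $u_n$ to have a denominator of factorial size. Yet the parameters $(A,B,\lambda)=(11,-1,3)$ and $(a,b,c,d)=(17,5,1,0)$ produce the integers
$$
\sum_{k=0}^n\binom{n}{k}^2\binom{n+k}{k}\quad\textup{and}\quad\sum_{k=0}^n\binom{n}{k}^2\binom{n+k}{k}^2,
$$
on which Ap\'ery \cite{Apery} built his irrationality proofs for $\zeta(2)$ and $\zeta(3)$.

Much is known about the arithmetic of such sequences. Delaygue \cite{Delaygue} bounded their $p$-adic valuations from below in terms of the digits of $n$, which settled conjectures of Beukers, and Malik and Straub \cite{MS} established Lucas congruences for the sporadic examples. These works start from an explicit formula for $u_n$, as a binomial sum or a constant term. In this article we start from the recurrence alone, and we ask how often its solution can be integral.

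\subsection{Zagier's conjecture on Ap\'ery-like numbers}

Following Beukers \cite{Beukers}, Zagier \cite{Zagier} made a large computer search for integral solutions of \eqref{rec2}. He conjectured that all nondegenerate ones have a modular parametrization. The conjecture is commonly stated as the completeness of his list.

\begin{conj}[Zagier, \cite{Zagier}]
Let $A$, $B$ and $\lambda$ be integers with $B(A^2-4B)\neq0$. If the solution of \eqref{rec2} is integral then, up to a scaling $(A,B,\lambda)\mapsto(kA,k^2B,k\lambda)$, the triple is $(0,-16,0)$ or one of
$$
(7,-8,2),\quad(9,27,3),\quad(10,9,3),\quad(11,-1,3),\quad(12,32,4),\quad(17,72,6).
$$
\end{conj}

Almkvist and Zudilin \cite{AZ} and Cooper \cite{Cooper} made similar searches for \eqref{rec3}. In the differential equation attached to \eqref{rec2}, the pair $(A,B)$ fixes the singular points, and $\lambda$ is an accessory parameter: it has no effect on the local exponents. Deciding which accessory parameters have good arithmetic behaviour is a problem that goes back to Dwork (see \cite{Dwork} and \cite{Beukers}).

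The Bombieri--Dwork conjecture predicts that an integral solution comes from geometry, where finiteness theorems such as that of Deligne \cite{Deligne} are available. Without this conjecture it was not known in general, as far as we are aware, that a given pair $(A,B)$ admits only finitely many $\lambda$. Some nondegeneracy is needed. For $(A,B)=(-1,0)$, every $\lambda=k(k+1)$ with $k\geq0$ gives the integers $u_n=\binom{k}{n}\binom{k+n}{n}$.
\medskip

We prove this finiteness in Theorem \ref{theo Ap}. It follows from Theorem \ref{theo main}, a statement on power series with prescribed local monodromy, for which we need a few definitions.

\subsection{Notations}

We regard $\Qb$ as a subfield of $\C$. If $f=\sum_{j\geq0}a_jt^j$ has its coefficients in a number field $K$, we measure their denominators by
$$
\tau(f):=\limsup_{j\to\infty}\frac1j\sum_{v\nmid\infty}\log\max\big(1,|a_0|_v,\dots,|a_j|_v\big),
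$$
where $|x|_v=|N_{K_v/\Q_p}(x)|_p^{1/[K:\Q]}$ for $v$ above $p$. This number does not depend on $K$. It vanishes if the $a_j$ are algebraic integers, it is finite for every $G$-function, and $\tau(f')\leq\tau(f)$. A series is \emph{holonomic} if it satisfies a nonzero linear differential equation with polynomial coefficients. We put $\theta:=t\frac{d}{dt}$.
\medskip

A \emph{Euclidean signature} is a finite set $S\subset\PP(\C)$ together with integers $m_s\geq2$, for $s$ in $S$, such that $\sum_{s\in S}(1-1/m_s)=2$. The possible orders are $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$. We put $m_s:=1$ for $s\notin S$, and $m:=m_0$.

Such a signature is classically uniformized by an elliptic function $\varphi:\C\to\PP(\C)$, obtained from $\wp$, $\wp'$, $\wp^2$ or $\wp^3$ by changes of coordinates. The fibres of $\varphi$ are the orbits of a discrete group $W$ of orientation-preserving isometries of $\C$. The stabilizer of a point $\omega$ above $s$ is generated by the rotation of angle $2\pi/m_s$ about $\omega$. We normalize $\varphi$ by $\varphi(z)=z^m+O(z^{m+1})$.

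We say that $\kappa>0$ is a \emph{bound} for the signature if, for some real $\alpha\geq1$,
\begin{equation}\label{bound}
|\alpha\varphi'|^2\leq2\kappa\big(1+|\alpha\varphi|^2\big)^2
\end{equation}
away from the poles of $\varphi$. Bounds exist, because the spherical derivative of $\varphi$ is continuous and doubly periodic.

For example, if $S=\{0,1/\alpha_1,1/\alpha_2,\infty\}$, then $\varphi'^2=4\varphi(1-\alpha_1\varphi)(1-\alpha_2\varphi)$. Let $\alpha\geq\max(1,|\alpha_1|,|\alpha_2|)$ and $y=|\alpha\varphi|$. We have $|\alpha\varphi'|^2\leq4\alpha y(1+y)^2\leq4\alpha(1+y^2)^2$, and so
\begin{equation}\label{bound4}
\kappa=2\alpha\quad\textup{is a bound for this signature.}
\end{equation}

A \emph{type} for a signature is a family $Q=(Q_s)_{s\in\PP(\C)}$ of monic polynomials in $\C[T]$ with $\deg Q_s=m_s$, $Q_s(0)\neq0$, and $Q_s=T-1$ for $s\notin S$. A convergent series $f\in\C[[t]]$ is \emph{of type $Q$} if:
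\begin{itemize}
\item for some finite set $\Sigma\supset S$, the germ $f$ continues analytically along every path which starts near $0$ and avoids $\Sigma$;
\item for every $s$ and every branch $h$ of $f$ near $s$, we have $Q_s(T_s)h=0$, where $T_s$ denotes continuation along a small positive loop around $s$.
\end{itemize}
Continuation of $f$ then depends only on homotopy classes in $\PP(\C)\setminus S$, so paths may cross $\Sigma\setminus S$ freely. The series of type $Q$ form a $\C[t]$-module stable under differentiation. In general they do not form a ring.

Finally, assume that $S\subset\PP(\Qb)$. Each automorphism $\sigma$ of $\Qb$ gives a conjugate signature, supported on $\sigma(S)$. Let $\mathcal{F}$ be a set of power series, each with coefficients in some number field. We call $\mathcal{F}$ \emph{admissible} if, for every $\sigma$, there is a type for the conjugate signature which is shared by all the series $f^\sigma$, $f\in\mathcal{F}$.

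\subsection{Main results}

Our principal theorem places no restriction on the position of the singular points.

\begin{theo}\label{theo main}
Consider a Euclidean signature supported on $\PP(\Qb)$, and let $\kappa$ be a bound for all its conjugates. Let $\mathcal{F}$ be an admissible set, and let $R$ be the dimension of its span over $\Qb(t)$.
\begin{enumerate}
\item If the coefficients of all $f$ in $\mathcal{F}$ are algebraic integers, then $R\leq\frac2m\,e^{3/2}\kappa$, and all $f$ in $\mathcal{F}$ are holonomic.
\item If all $f$ in $\mathcal{F}$ are holonomic and satisfy $\tau(f)\leq\tau$, then $R\leq\frac2m\,e^{3/2+4\tau/m}\kappa$.
\end{enumerate}
\end{theo}

For Ap\'ery-like recurrences, this gives the following.

\begin{theo}\label{theo Ap}
\leavevmode
\begin{enumerate}
\item Let $A$ and $B$ be integers with $B(A^2-4B)\neq0$, and let $\alpha$ be the largest modulus of a root of $X^2-AX+B$. There are at most $e^{3/2}\alpha$ complex numbers $\lambda$ for which the solution of \eqref{rec2} consists of algebraic integers. More generally, for every $\tau\geq0$, at most $e^{3/2+2\tau}\alpha$ algebraic numbers $\lambda$ satisfy $\tau(\sum u_nt^n)\leq\tau$.
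\item Let $a$, $c$ and $d$ be integers with $c(a^2-c)\neq0$. There are only finitely many complex numbers $b$ for which the solution of \eqref{rec3} consists of algebraic integers. If $d=0$, there are at most $4e^{3/2}\alpha$ of them, where $\alpha$ is the largest modulus of a root of $X^2-2aX+c$.
\end{enumerate}
\end{theo}

\begin{Remark}
Theorem \ref{theo Ap} does not prove Zagier's conjecture. It gives no bound for $A$ and $B$, and it bounds the number of values of $\lambda$ but not their size.
\end{Remark}

Both recurrences lead to Heun equations. Fix distinct nonzero algebraic numbers $\alpha_1,\alpha_2$, and put $P(t):=(1-\alpha_1t)(1-\alpha_2t)$ and $S:=\{0,1/\alpha_1,1/\alpha_2,\infty\}$. For $s$ in $S$, fix algebraic exponents $\mu_s,\mu_s'$ with $\sum_{s}(\mu_s+\mu'_s)=2$. The monic Fuchsian operators of order two with these exponents and no other singularity form a line
$$
\mathcal{L}_q=\mathcal{L}_0+\frac{q}{tP(t)},\qquad\mathcal{L}_0\in\Qb(t)\Big[\frac{d}{dt}\Big].
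$$
We call $q$ \emph{exceptional} if the monodromy of $\mathcal{L}_q$ is reducible, or if its local monodromy at some point of $S$ is scalar. Only finitely many $q$ are exceptional, by Lemma \ref{lemme exc} below.

\begin{theo}\label{theo Heun}
Let $\alpha\geq1$ be at least the modulus of every conjugate of $\alpha_1$ and $\alpha_2$, and let $\tau\geq0$. There are at most $e^{3/2+2\tau}\alpha$ non-exceptional $q$ in $\Qb$ such that $\mathcal{L}_q$ has a nonzero solution $f\in\Qb[[t]]$ with $\tau(f)\leq\tau$.
\end{theo}

Theorem \ref{theo main} belongs to the line of algebraization results of D.~V. and G.~V. Chudnovsky \cite{CC}, Andr\'e \cite{Andre} and Bost \cite{Bost}. Their quantitative forms are the holonomy bounds of Calegari, Dimitrov and Tang \cite{CDT1}, \cite{CDT2} and of Bost and Charles \cite{BC}. These results require $f$ to become single-valued after pullback to a large enough disc. That property passes to the powers of $f$, so for series with integer coefficients it forces $f$ to be algebraic. It therefore cannot hold for the generating series of Ap\'ery's numbers.

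When $Q_s=T^{m_s}-1$, the function $f\circ\varphi$ is single-valued and we are in the classical situation. The use of elliptic functions there is due to \cite{CC}, and the use of orbifolds to enlarge the disc is central to \cite{CDT1}. The new point in Theorem \ref{theo main} is that only the degree of $Q_s$ matters. The unipotent relation $(T_s-1)^2=0$ serves as well as $T_s^2=1$, although the monodromy group may then be free.

\subsection{Auxiliary results}

Theorem \ref{theo main} is deduced from two analytic statements. We fix a Euclidean signature and a type $Q$, and we put $\Omega:=\varphi^{-1}(S)\cup\{0\}$. A point $z\in\C$ is \emph{generic} if no point of $Wz$ lies on a line through two points of $\Omega$. Almost every point is generic.

A \emph{chain} $\gamma$ ending at a generic point $z$ consists of the following data:
\begin{itemize}
\item a broken line with vertices $\omega_0=0,\omega_1,\dots,\omega_k$ in $\Omega$ and $\omega_{k+1}=z$, where $k\geq0$, whose sides have positive length and meet $\Omega$ only at their ends;
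\item for $1\leq i\leq k$, an \emph{angle} $\vartheta_i\in\mathbb{R}$, which is an argument of $(\omega_{i+1}-\omega_i)/(\omega_{i-1}-\omega_i)$.
\end{itemize}
Its length $\ell(\gamma)$ is that of the broken line. It defines a path, which follows the broken line and goes round each $\omega_i$ along a small circular arc of signed angle $\vartheta_i$. If $f$ is of type $Q$ and $\varphi(z)\notin\Sigma$, we write $f_\gamma$ for the germ at $\varphi(z)$ obtained by continuing $f$ along the image of this path under $\varphi$. We write $f_z$ for the germ given by the segment $[0,z]$, whenever this segment meets $\Omega$ only at $0$.

\begin{propo}\label{propo chain}
For all $L,\Theta>0$, there is a constant $C\geq1$ with the following property. Let $f$ be of type $Q$. Let $\gamma$ be a chain of length at most $L$, with angles at most $\Theta$ in absolute value, ending at a point $z$ with $\varphi(z)\notin\Sigma$. Then
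$$
f_\gamma=\sum_{z'\in Wz,\ |z'|\leq\ell(\gamma)}c_{z'}f_{z'},\quad\textup{where}\quad c_{z'}\in\C\quad\textup{and}\quad\sum|c_{z'}|\leq C.
$$
\end{propo}

The relations $Q_s(T_s)=0$ define the generalized double affine Hecke algebras of Etingof, Oblomkov and Rains \cite{EOR}, which deform the group algebra of $W$. Proposition \ref{propo chain} may be viewed as a metric form of the fact that these algebras are spanned by elements indexed by $W$. It shows that the jumps of the radial continuation of $f\circ\varphi$ are governed by values taken nearer to the origin. This recalls Nuttall's ordering of sheets in Hermite--Pad\'e approximation \cite{Nuttall}, and it is enough for a Schwarz lemma.

\begin{propo}\label{propo Schwarz}
Let $\kappa$ and $\alpha$ satisfy \eqref{bound}, and put
$$
\psi(x):=\frac{mx}{2}\log\frac{2e\kappa}{mx}\quad(x>0),\qquad\psi(0):=0.
$$
Let $f_1,\dots,f_R$ be of type $Q$, and let $X,\delta>0$. The following holds for all large enough $n$. If $P_1,\dots,P_R\in\C[t]$ satisfy $|P_k(t)|\leq(1+|\alpha t|^2)^{n/2}$ on $\C$, and if
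$$
P_1f_1+\cdots+P_Rf_R=\xi t^j+O(t^{j+1})\quad\textup{with}\quad0\leq j\leq Xn,
$$
then $\log|\xi|\leq n\big(\psi(j/n)+\delta\big)$.
\end{propo}

This is the estimate that one would obtain if the functions $f_k\circ\varphi$ were single-valued. A determinant estimate which gains from cusps in the presence of unipotent monodromy also occurs, for modular forms, in the recent work of Wang, Yi and Zhang \cite{WYZ}.

\subsection{Application of Theorem \ref{theo main}}

Theorem \ref{theo main} allows any order and any number of apparent singularities. The following table lists some equations to which it applies, once their local monodromy is fixed up to conjugacy. Only non-apparent singular points are counted.
$$
{\renewcommand{\arraystretch}{1.5}
\begin{array}{|c|c|c|l|}
\hline
\textup{Signature}&\textup{Order}&\textup{Singular points}&\textup{Local minimal polynomials}\\\hline
(2,2,2,2)&2&4&\textup{no condition}\\\hline
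(3,3,3)&3&3&\textup{no condition}\\\hline
(2,4,4)&4&3&\textup{one is quadratic}\\\hline
(2,3,6)&6&3&\textup{one is quadratic, another is cubic}\\\hline
\end{array}}
$$
For all of them we obtain a finiteness theorem in the style of \cite{Deligne}, with a bound on denominators in place of a variation of Hodge structure.

\begin{coro}
Fix a Euclidean signature supported on $\PP(\Qb)$, a type $Q$ whose roots are roots of unity, and $\tau\geq0$. Consider the Fuchsian operators over $\Qb(t)$ whose monodromy is irreducible, whose local monodromy at every $s$ is annihilated by $Q_s$, and which have a nonzero solution $f\in\Qb[[t]]$ with $\tau(f)\leq\tau$. Their monodromy representations fall into finitely many isomorphism classes.
\end{coro}

Indeed, the exponents of these operators are rational, so Galois conjugation of their formal local solutions preserves the Jordan form of each local monodromy. The solutions $f$ and their derivatives thus form an admissible set. Each $f$ generates a simple differential submodule of $\C((t))$ over $\C(t)$, which determines the monodromy. A sum of pairwise non-isomorphic simple modules is direct, so Theorem \ref{theo main} bounds the number of classes.
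\medskip

The order of magnitude in Theorem \ref{theo main}(1) cannot be improved for the signature $(2,2,2,2)$. To see this, take $\varphi'^2=4\varphi(1-\varphi^2)$. Then $\varphi(2z)=D(\varphi(z))$ with $D(t)=4t(1-t^2)/(1+t^2)^2$. Since $D(4t)\in16(t+t^2\Z[[t]])$, the compositional inverse $\iota$ of $D$ satisfies $\iota(16t)\in4t\Z[[t]]$. Hence the $k$-th iterate of $\iota$ gives a series $g(t):=\iota^{\circ k}(4^{k+1}t)$ in $\Z[[t]]$. It is algebraic of degree $4^k$, and it is ramified only above $0$, $\pm4^{-k-1}$ and $\infty$, to order at most two. Its powers span a space of dimension $4^k$, while Theorem \ref{theo main} and \eqref{bound4} give the upper bound $36\cdot4^k$.

\subsection{Structure of the article}

In Section \ref{section Heun}, we derive Theorem \ref{theo Heun} from Theorem \ref{theo main}. Section \ref{section Ap} specializes it to the recurrences \eqref{rec2} and \eqref{rec3}. Section \ref{section main}, which is independent of the two preceding ones, contains the proofs of Propositions \ref{propo chain} and \ref{propo Schwarz} and of Theorem~\ref{theo main}.

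\section{Proof of Theorem \ref{theo Heun}}\label{section Heun}

We need two classical facts about Heun equations, and we include their proofs.

\begin{lemme}\label{lemme exc}
Only finitely many $q$ are exceptional. There is none if no difference $\mu_s-\mu_s'$ is a nonzero integer and no sum of four exponents, one from each point of $S$, is an integer $\leq0$.
\end{lemme}

\begin{proof}
If the monodromy is reducible, then some solution has a rational logarithmic derivative. After renaming the exponents, it reads $\prod_{s\neq\infty}(t-s)^{\mu_s}H(t)$, where $H$ is a polynomial of degree $-\sum_{s\in S}\mu_s$. Such functions lie in finitely many finite-dimensional spaces, independent of $q$. They are eigenvectors of $-tP(t)\mathcal{L}_0$ with eigenvalue $q$. Eigenvectors with distinct eigenvalues are linearly independent, so only finitely many $q$ occur.

If the local monodromy at $s$ is scalar, then $|\mu_s-\mu'_s|$ is an integer $k\geq1$, because equal exponents force a logarithm. Take $x=t-s$, or $x=1/t$ if $s=\infty$, and write the equation as a monic one in $x\frac{d}{dx}$. The parameter then enters through a term $q\,(c_sx+O(x^2))$ with $c_s\neq0$. In Frobenius' method for the smaller exponent, the $j$-th coefficient is therefore a polynomial of degree $j$ in $q$ for $j<k$. The obstruction at step $k$ is a polynomial of degree exactly $k$, and $q$ must be one of its roots.

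Under the hypotheses of the second assertion, neither case can arise.
\end{proof}

\begin{lemme}\label{lemme distinct}
If $q$ and $\tilde q$ are distinct and not exceptional, then the monodromy representations of $\mathcal{L}_q$ and $\mathcal{L}_{\tilde q}$ are not isomorphic.
\end{lemme}

\begin{proof}
Suppose that bases of solutions $(y_1,y_2)$ and $(\tilde y_1,\tilde y_2)$ have the same monodromy matrices. The function
$$
w:=\frac{y_1\tilde y_2-y_2\tilde y_1}{y_1y_2'-y_2y_1'}
$$
is single-valued and holomorphic outside $S$. It is unchanged when both bases undergo the same linear substitution.

Let $s\in S$, with local coordinate $x$ as above. If the local monodromy has distinct eigenvalues, choose $y_1$ and $y_2$ to be eigenvectors. Otherwise it is a Jordan block, and we choose $y_1$ on its unique eigenline, which belongs to the larger exponent. In both cases $\tilde y_i$ has the same exponent as $y_i$, so the numerator of $w$ is $x^{\mu_s+\mu'_s}O(|\log x|)$ in a sector. The denominator has exact order $\mu_s+\mu'_s-1$ in $x$ if $s$ is finite, and $\mu_s+\mu'_s+1$ if $s=\infty$.

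Thus $w$ is a polynomial of degree at most one with three zeros, and $w=0$. It follows that $\tilde y_i=hy_i$ for some function $h$. The two Wronskians are proportional, as they are determined by the exponents. Hence $h^2$ is constant, the two operators have the same solutions, and $q=\tilde q$.
\end{proof}

Now let $q_1,\dots,q_r$ be distinct non-exceptional values, with solutions $f_1,\dots,f_r$ as in Theorem \ref{theo Heun}. Give $S$ the signature $(2,2,2,2)$, so that $m=2$. For every automorphism $\sigma$ of $\Qb$, the operators $\mathcal{L}_{q_k}^\sigma$ all have the exponents $\sigma(\mu_s)$ and $\sigma(\mu_s')$ at $\sigma(s)$. By the Cayley--Hamilton theorem, their local monodromies at this point are annihilated by
$$
\big(T-e^{2\pi i\sigma(\mu_s)}\big)\big(T-e^{2\pi i\sigma(\mu'_s)}\big).
$$
So $\{f_1,f_1',\dots,f_r,f_r'\}$ is admissible.

The differential modules $\C(t)f_k+\C(t)f_k'$ are simple of dimension two, and they are pairwise non-isomorphic by Lemma \ref{lemme distinct}. Their sum in $\C((t))$ is therefore direct. Theorem~\ref{theo main}(2) and \eqref{bound4} give $2r\leq e^{3/2+2\tau}\cdot2\alpha$, which is the required bound.
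$\hfill\square$

\section{Proof of Theorem \ref{theo Ap}}\label{section Ap}

We have $u_1=\lambda$ in \eqref{rec2} and $u_1=b$ in \eqref{rec3}, so only algebraic parameters have to be considered. Moreover $\alpha\geq1$, since $B$ and $c$ are nonzero integers.
\medskip

We begin with Assertion (1). Put $P(t)=1-At+Bt^2$. The recurrence \eqref{rec2} says that $f=\sum u_nt^n$ satisfies
$$
\big(tP(t)f'\big)'+(Bt-\lambda)f=0.
$$
This is a family $\mathcal{L}_q$ with $q=-\lambda$, and $\alpha_1,\alpha_2$ are the roots of $X^2-AX+B$. The exponents are $(0,0)$ at the three finite singular points and $(1,1)$ at infinity. By Lemma \ref{lemme exc} no value is exceptional, and Theorem \ref{theo Heun} gives the result.
\medskip

We turn to Assertion (2). The generating series $f$ of \eqref{rec3} is the only series in $1+t\Qb[[t]]$ annihilated by
\begin{equation}\label{op3}
\theta^3-t(2\theta+1)(a\theta^2+a\theta+b)+t^2(\theta+1)\big(c(\theta+1)^2+d\big).
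\end{equation}
This operator is known to be a symmetric square (see \cite{ASZ}). Explicitly, put
$$
P=1-2at+ct^2,\qquad H=\frac b2\,t-\frac{c+d}{4}\,t^2,\qquad\partial=\sqrt{P}\,\theta,
$$
and let $y\in1+t\Qb[[t]]$ be the solution of
\begin{equation}\label{op2}
\partial^2y-Hy=P\theta^2y+\tfrac12(\theta P)\theta y-Hy=0.
\end{equation}
Then $y^2$ is annihilated by $\partial^3-4H\partial-2\partial(H)$. After division by $\sqrt P$, this operator becomes
$$
P\theta^3+\tfrac32(\theta P)\theta^2+\tfrac12(\theta^2P)\theta-4H\theta-2(\theta H),
$$
which equals \eqref{op3}. Hence $f=y^2$.

Since $\sqrt{1+4x}\in\Z[[x]]$, the coefficients of $y(4t)$ are algebraic integers whenever those of $f$ are. Equation \eqref{op2} is a family $\mathcal{L}_q$ with $q=-b/2$. Its exponents are $(0,0)$ at $0$, $(0,\frac12)$ at the two roots of $P$, and $\frac12\big(1\pm\sqrt{-d/c}\big)$ at infinity. We replace $t$ by $4t$, which multiplies $\alpha$ by $4$, and we apply Theorem \ref{theo Heun} with $\tau=0$. At most $4e^{3/2}\alpha$ non-exceptional values of $b$ remain. By Lemma \ref{lemme exc} there are finitely many exceptional values, and none if $d=0$.
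$\hfill\square$

\section{Proof of Theorem \ref{theo main}}\label{section main}

\subsection{Straightening of chains}\label{section chain}

We first describe how to \emph{tighten a corner}. Let $x_0\in\Omega$, $x_1$ and $x_2$ be the vertices of a nondegenerate triangle whose boundary contains no point of $\Omega$ except $x_0$ and possibly $x_1$. Consider the path from $x_0$ to $x_2$ along the two sides which meet at $x_1$, passing $x_1$ on the inside of the triangle.

Form the convex hull of $x_0$, $x_2$ and the points of $\Omega$ interior to the triangle. Its boundary consists of $[x_0,x_2]$ and of a broken line $\Gamma$ from $x_0$ to $x_2$. If there is no interior point, we take $\Gamma=[x_0,x_2]$. By convexity, $\Gamma$ is strictly shorter than $|x_1-x_0|+|x_2-x_1|$.

No point of $\Omega$ lies strictly between $\Gamma$ and the two sides. So our path can be deformed, without crossing $\Omega$, into the path which follows $\Gamma$ and goes round each point of $\Omega$ on $\Gamma$ on the outside of the hull. The angles at these points are less than $2\pi$ in absolute value, and the direction in which the path leaves $x_0$ turns by less than $\pi$. If $x_0$ is the initial vertex $\omega_0$, this turn does not affect the continuation, because $f\circ\varphi$ is holomorphic there.

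\begin{proof}[Proof of Proposition \ref{propo chain}]
If $k=0$, there is nothing to prove. Assume that $k\geq1$, put $s=\varphi(\omega_k)$, and let $w\in W$ be the rotation of angle $2\pi/m_s$ about $\omega_k$. For $j\in\Z$, let $\gamma_j$ be the chain obtained from $\gamma$ by replacing $z$ with $w^jz$ and $\vartheta_k$ with $\vartheta_k+2\pi j/m_s$. All these chains have the same length, and their last sides have the same image under $\varphi$. An arc of angle $2\pi/m_s$ about $\omega_k$ is mapped to a loop winding once around $s$. Writing $Q_s=\sum_iq_iT^i$, we therefore have
$$
\sum_{i=0}^{m_s}q_if_{\gamma_{j+i}}=0\qquad(j\in\Z).
$$
Since $q_0q_{m_s}\neq0$, the germ $f_\gamma$ is a linear combination of any $m_s$ consecutive germs $f_{\gamma_j}$.

As $z$ is generic, none of the angles $\vartheta_k+2\pi j/m_s$ belongs to $\pi\Z$. Exactly $m_s$ of them lie in $(-\pi,\pi)$, and they correspond to consecutive values of $j$. We express $f_\gamma$ in terms of these germs. The coefficients are bounded in terms of $Q$ and of a bound for $|\vartheta_k|$.

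For each such $j$, the arc about $\omega_k$ lies inside the triangle with vertices $\omega_{k-1}$, $\omega_k$ and $w^jz$. By genericity, the boundary of this triangle meets $\Omega$ only at $\omega_{k-1}$ and $\omega_k$. Tightening the corner replaces $\gamma_j$ by a strictly shorter chain which gives the same germ.

We repeat this operation until only segments remain. The points of $\Omega$ are uniformly separated, and the number of points of an orbit of $W$ in a disc of radius $L$ is bounded independently of the orbit. Hence the number of broken lines of length at most $L$ which underlie a chain ending in $Wz$ is bounded in terms of $L$ alone. The length decreases at each step, so the depth of the recursion is bounded too. Each step changes one old angle by less than $\pi$, and the new angles are less than $2\pi$ in absolute value. All the angles, and so all the coefficients, remain bounded. Finally, each segment $[0,z']$ obtained at the end has length $|z'|\leq\ell(\gamma)$.
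\end{proof}

\subsection{A Schwarz lemma for multivalued functions}

We apply the maximum principle to the radial continuation on a slit disc. Proposition \ref{propo chain} will show that the slits cannot carry the maximum.

\begin{proof}[Proof of Proposition \ref{propo Schwarz}]
Since $\psi$ is continuous on $[0,X]$, it is enough to consider a sequence of forms $F=\sum_kP_kf_k=\xi t^j+O(t^{j+1})$ with $n\to\infty$ and $j/n\to x$, and to prove that $\limsup\frac1n\log|\xi|\leq\psi(x)$. We do not display the dependence of $F$, $j$ and $\xi$ on $n$, and we may assume that $\xi\neq0$.

If $x=0$, Cauchy's inequality on a small circle $|t|=r$ bounds the upper limit by $\frac12\log(1+\alpha^2r^2)$, and we let $r$ tend to $0$. Assume that $x>0$, and fix $\rho>0$ with $2\kappa\rho^2<mx$. We shall prove that
\begin{equation}\label{goal}
\limsup\frac1n\log|\xi|\leq\kappa\rho^2-mx\log\rho.
\end{equation}
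This suffices, because the right-hand side tends to $\psi(x)$ as $2\kappa\rho^2$ tends to $mx$.
\medskip

\emph{Step 1: the slit disc.} The \emph{cuts} are the half-lines $\{r\omega:r\geq1\}$ with $\omega\in\Omega\setminus\{0\}$. Let $\mathcal{D}$ be the disc $|z|<\rho$ with the cuts removed. We call $z$ a \emph{tie} if $|z|\leq\rho$, if $z$ lies on a cut, and if $|wz|=|z|$ for some $w\in W$ with $w(0)\neq0$.

There are finitely many ties. Indeed, only finitely many cuts and elements $w$ are involved, and the equation $|wz|=|z|$ defines the perpendicular bisector of $0$ and $w^{-1}(0)$, which meets each cut at most once.

Choose a finite set $\Sigma\subset\PP(\C)$ which contains $S$, $0$, $\infty$, the singular points of all the $f_k$, and the images of the ties under $\varphi$.
\medskip

\emph{Step 2: the weights.} Let
$$
\operatorname{dist}(t,s):=\frac{|\alpha t-\alpha s|}{(1+|\alpha t|^2)^{1/2}(1+|\alpha s|^2)^{1/2}}\leq1
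$$
be the chordal distance, extended to $\infty$ by continuity, and put
$$
V(t):=\sum_{s\in\Sigma}\log\operatorname{dist}(t,s)\leq0.
$$
Let $\varepsilon>0$ be so small that $\kappa':=\kappa(1+\varepsilon\,\#\Sigma)+\varepsilon$ satisfies $2\kappa'\rho^2<mx$. For a germ $h$ at a point $t\notin\Sigma$, and for $r>0$, we put
\begin{align*}
U(h)&:=\frac1n\log|h(t)|-\frac12\log\big(1+|\alpha t|^2\big)+\varepsilon V(t),\\
\beta_n(r)&:=m\Big(\frac jn+\varepsilon\Big)\log r-\kappa'r^2.
\end{align*}
Let $\beta$ be the limit of $\beta_n$, obtained by replacing $j/n$ with $x$. Both $\beta$ and, for large $n$, $\beta_n$ are increasing on $(0,\rho]$.

By \eqref{bound}, the Laplacian of $\frac12\log(1+|\alpha\varphi|^2)$ is at most $4\kappa$. So, if $h_z$ denotes the germ at $\varphi(z)$ of a branch of $F$ which is continued as $z$ moves in a disc disjoint from $\varphi^{-1}(\Sigma)$, then
\begin{equation}\label{subharm}
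z\mapsto U(h_z)-\beta_n(|z|)-\varepsilon|z|^2\quad\textup{is subharmonic.}
\end{equation}
For $z\in\mathcal{D}\setminus\varphi^{-1}(\Sigma)$, we put
$$
v(z):=U(F_z)-\beta_n(|z|).
$$
The functions $F(\varphi(z))/z^{mj}$ and $\varphi(z)/z^m$ are holomorphic at $0$, with values $\xi$ and $1$. Hence $v$ extends continuously to $0$, the function $v-\varepsilon|z|^2$ is subharmonic near $0$, and
\begin{equation}\label{origin}
v(0)=\frac1n\log|\xi|+\varepsilon V_0,
\end{equation}
where $V_0$ depends only on $\Sigma$ and $\alpha$.
\medskip

\emph{Step 3: location of the maximum.} Fix $r_0>0$ such that the disc $|z|\leq r_0$ lies in $\mathcal{D}$ and meets $\varphi^{-1}(\Sigma)$ only at $0$. Fix $H$ with $\varepsilon H>\beta(\rho)-\beta(r_0)$, and put
$$
\mathcal{K}:=\big\{z\in\mathcal{D}\,:\,|z|\leq r_0\ \textup{ or }\ V(\varphi(z))\geq-H\big\}.
$$
The radial continuations of the finitely many functions $f_k\circ\varphi$ are bounded on $\mathcal{K}$. This follows by compactness, since near a point of a cut they consist of two holomorphic branches. The hypothesis on the $P_k$ then gives, uniformly on $\mathcal{K}\setminus\{0\}$,
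\begin{equation}\label{apriori}
v(z)\leq\varepsilon V(\varphi(z))-\beta_n(|z|)+O(1/n).
\end{equation}
In particular $M_n:=\sup_{\mathcal{K}}v$ is finite. We claim that
\begin{equation}\label{claim}
\limsup M_n\leq-\beta(\rho).
\end{equation}

Suppose not, and choose $z_n\in\mathcal{K}$ with $v(z_n)\geq M_n-1/n$. After passing to a subsequence, we have $\liminf M_n>-\beta(\rho)$, and $z_n$ tends to a point $z_*$. If $|z_*|\geq r_0$, then \eqref{apriori} yields
$$
\varepsilon V(\varphi(z_*))-\beta(|z_*|)>-\beta(\rho),
$$
so that $|z_*|<\rho$ and $V(\varphi(z_*))>-H$.

In every case we can therefore choose $r>0$, independent of $n$, such that the closed disc $\mathcal{B}$ of centre $z_*$ and radius $2r$ lies in $|z|<\rho$ and satisfies $\mathcal{B}\cap\mathcal{D}\subset\mathcal{K}$. If $|z_*|\geq r_0$, we also require that $V\circ\varphi>-H$ on $\mathcal{B}$. We shall shrink $r$ once more below, and we only consider $n$ with $|z_n-z_*|\leq r$.
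\medskip

\emph{Step 4: crossing a cut.} We construct a function $\tilde v$ on $\mathcal{B}$ such that $\tilde v-\varepsilon|z|^2$ is subharmonic, $\tilde v(z_n)=v(z_n)$, and
\begin{equation}\label{domin}
\tilde v\leq M_n+\frac{\log C}{n}\quad\textup{almost everywhere on }\mathcal{B},
\end{equation}
with $C$ independent of $n$. If $z_*\in\mathcal{D}$, we shrink $r$ so that $\mathcal{B}\subset\mathcal{D}$, and we take $\tilde v=v$.

Assume that $z_*$ lies on a cut. Then $|z_*|>r_0$ and $\varphi(z_*)\notin\Sigma$, so $z_*$ is not a tie. As $W$ is discrete, we can shrink $r$ so that every $w\in W$ with $|wz_*|\leq|z_*|+6r$ either fixes $0$ or satisfies $|wz_*|\leq|z_*|-4r$. Consequently, for $z\in\mathcal{B}$ and $w\in W$,
\begin{equation}\label{nearer}
|wz|\leq|z_*|+4r\quad\Longrightarrow\quad|wz|\leq|z|.
\end{equation}
For $z\in\mathcal{B}$, let $h_z$ be the continuation of $F_{z_n}$ along the image of $[z_n,z]$, and put $\tilde v(z):=U(h_z)-\beta_n(|z|)$. The required subharmonicity is \eqref{subharm}.

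Let $z\in\mathcal{B}$ be generic and not collinear with $0$ and $z_n$. The boundary of the triangle with vertices $0$, $z_n$ and $z$ meets $\Omega$ only at $0$. Tightening the corner at $z_n$, as in Section~\ref{section chain}, shows that $h_z=F_\gamma$ for a chain $\gamma$ of length at most $|z_*|+4r$, with angles less than $2\pi$ in absolute value. By Proposition \ref{propo chain} and \eqref{nearer}, we obtain
$$
U(h_z)\leq\frac{\log C}{n}+\max\big\{U(F_{z'})\,:\,z'\in Wz,\ |z'|\leq|z|\big\}.
$$
Each of these points $z'$ is generic and satisfies $\varphi(z')=\varphi(z)$, so it belongs to $\mathcal{K}$. Therefore
$$
U(F_{z'})\leq M_n+\beta_n(|z'|)\leq M_n+\beta_n(|z|),
$$
and \eqref{domin} follows.
\medskip

\emph{Step 5: conclusion.} The mean of $|z|^2$ on the disc of centre $z_n$ and radius $r$ is $|z_n|^2+r^2/2$. The mean value inequality for $\tilde v-\varepsilon|z|^2$ on this disc, together with \eqref{domin}, gives
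$$
M_n-\frac1n\leq\tilde v(z_n)\leq M_n+\frac{\log C}{n}-\frac{\varepsilon r^2}{2}.
$$
This is false for large $n$, and \eqref{claim} is proved. By \eqref{origin}, we get
$$
\limsup\frac1n\log|\xi|\leq\kappa'\rho^2-m(x+\varepsilon)\log\rho-\varepsilon V_0.
$$
The set $\Sigma$ does not depend on $\varepsilon$. Letting $\varepsilon$ tend to $0$, we obtain \eqref{goal}.
\end{proof}

\subsection{Last step in the proof of Theorem \ref{theo main}}

What remains is a determinant argument of the usual kind (compare \cite{Bost} and \cite{CDT2}). For Assertion (2), we use Shidlovskii's lemma in the following form (see \cite[Chapter 3]{Shid} or \cite[Theorem 3.2.8]{CDT2}).
\begin{quote}
Let $K$ be a number field, and let $f_1,\dots,f_R\in K[[t]]$ be linearly independent over $K(t)$, with a $K(t)$-span stable under differentiation. There is a constant $c_0$ such that every nonzero form $\sum_kP_kf_k$ with $P_k\in K[t]$ and $\deg P_k\leq n$ vanishes at $0$ to order at most $Rn+c_0$.
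\end{quote}

Adding to $\mathcal{F}$ the successive derivatives of its elements preserves the hypotheses, so we assume that $\mathcal{F}$ is stable under differentiation. The holonomy in Assertion (1) will then follow from the finiteness of the dimension. In that case we put $\tau=0$.

Suppose, for a contradiction, that $\mathcal{F}$ contains series $f_1,\dots,f_R$, linearly independent over $\Qb(t)$, with
\begin{equation}\label{toolarge}
R>\frac2m\,e^{3/2+4\tau/m}\kappa.
\end{equation}
In case (2) the $f_k$ are holonomic, so we may enlarge $R$ and assume that their span is stable under differentiation. Let $K$ be a number field containing their coefficients.

Let $n$ be large and $N=Rn$. The $N$ series $t^if_k$, with $0\leq i<n$ and $1\leq k\leq R$, are linearly independent over $K$. The nonzero elements of their span have exactly $N$ distinct orders of vanishing $j_1<\cdots<j_N$ at $0$. Let $\Delta\in K$ be the determinant whose columns list the coefficients of $t^{j_1},\dots,t^{j_N}$ in these series. Then $\Delta\neq0$.
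\medskip

We first bound $\Delta$ at an embedding $\sigma$ of $K$, which we extend to an automorphism of $\Qb$. The series $f_k^\sigma$ share a type for the conjugate signature, which has the same integer $m$ and admits the bound $\kappa$. Give the complex span of the $t^if_k^\sigma$ the Hermitian product for which these series are orthonormal. Choose an orthonormal basis $F_1,\dots,F_N$ adapted to the filtration by order of vanishing, so that $F_l=\xi_lt^{j_l}+O(t^{j_l+1})$. Then
$$
|\sigma(\Delta)|=|\xi_1\cdots\xi_N|.
$$
Each $F_l$ is a form $\sum_kP_kf_k^\sigma$ with $|P_k(t)|\leq n(1+|\alpha t|^2)^{n/2}$, because $\alpha\geq1$.

If $j_l\leq Rn$, Proposition \ref{propo Schwarz} applied to $F_l/n$ gives $\log|\xi_l|\leq n\psi(j_l/n)+o(n)$. If $j_l>Rn$, we apply it with $n':=\lceil j_l/R\rceil>n$ in place of $n$. Since $\psi(R)<0$ by \eqref{toolarge}, we get
$$
\log|\xi_l|\leq n'\big(\psi(R)+o(1)\big)\leq n\psi(R)+o(n).
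$$
Both estimates are uniform in $l$. The function $\psi$ is concave and $\psi(0)=0>\psi(R)$, so $\psi\geq\psi(R)$ on $[0,R]$. As the $j_l$ are distinct, it follows that
\begin{equation}\label{arch}
\log|\sigma(\Delta)|\leq n\sum_{j=0}^{N-1}\psi\Big(\frac jn\Big)+o(n^2)=\frac{mR^2n^2}{4}\log\frac{2e^{3/2}\kappa}{mR}+o(n^2),
\end{equation}
where we evaluated the Riemann sum by $\int_0^R\psi(x)\,dx$.
\medskip

At the finite places, we have
\begin{equation}\label{nonarch}
\sum_{v\nmid\infty}\log|\Delta|_v\leq\tau R^2n^2+o(n^2).
\end{equation}
In case (1), this holds because $\Delta$ is an algebraic integer. In case (2), Shidlovskii's lemma gives $j_N\leq Rn+c_0$. The ultrametric inequality bounds $|\Delta|_v$ by the product of the largest entries of the columns, and each of the $Rn$ columns contributes at most $\tau Rn+o(n)$ to the sum.

The product formula, combined with \eqref{arch} and \eqref{nonarch}, now yields
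$$
0\leq\frac m4\log\frac{2e^{3/2}\kappa}{mR}+\tau.
$$
This contradicts \eqref{toolarge}, and Theorem \ref{theo main} follows.
$\hfill\square$

\end{document}
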